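# Tight Size Bounds for Sums-of-Squares Refutations of Clique Formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $n$-vertex graphs without $k$-cliques for which every sums-of-squares (SOS) refutation of the standard $k$-clique formula has size $n^{\Omega(k)}$, for all $k$ from a constant up to $n^{1-\varepsilon}$. The refutation may have any degree, may use arbitrary real coefficients, and may use separate variables for negated literals. Exhaustive search is therefore optimal for SOS up to the constant in the exponent. This settles a problem of Lauria and Nordström, and gives the same bound for Sherali-Adams, polynomial calculus over the reals, and resolution. The hardness survives a large gap: there are graphs with no $s$-clique on which refuting a $k$-clique takes size $n^{\Omega(s/\log^2k)}$. The proof averages a matrix-valued function over a constant-size gadget so that it becomes exactly the square of a low-degree matrix polynomial.

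## 1 Introduction

Consider polynomial inequalities $h_1\ge0,\dots,h_m\ge0$ in Boolean variables. One way to certify that they have no solution is to find polynomials $p_{j,l}$ such that

$$-1=\sum_l p_{0,l}^2+\sum_{j=1}^m h_j\sum_l p_{j,l}^2 \tag{1.1}$$

holds on every Boolean assignment. Such an identity is a *sums-of-squares (SOS) refutation*. Its two basic complexity measures are degree and *size*, the number of monomials used.

Size is the harder measure to bound from below, since a refutation can be sparse and still have high degree. Lauria and Nordström [LN15] found formulas that are refutable in degree $d$ but need size $n^{\Omega(d)}$. They proved a degree lower bound for the formula asserting that a graph has a $k$-clique, and obtained a size bound after relativizing this formula. They asked for size lower bounds for the clique formula itself, over any family of graphs, and noted that for constant $k$ this was open even for resolution.

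Trying all $k$-tuples of vertices gives a refutation of size $n^{O(k)}$, so the question is whether any reasoning available in SOS does substantially better. Matching lower bounds were proved for tree-like resolution [BGL13] and later for regular resolution [ABR+21], in both cases on random graphs. A recent preprint of Atserias [Ats26] announces a worst-case $n^{\Omega(k)}$ bound for general resolution. Our argument is independent of it. Among semialgebraic systems, the closest result we know is by de Rezende, Potechin, and Risse [dRPR24], who proved average-case bounds for Sherali-Adams with polynomially bounded coefficients. More is known when vertices are encoded in binary; see [dREG+26].

For SOS there are strong degree lower bounds on random graphs [BHK+19, Pan21], but the usual routes from degree to size are blocked. The general trade-off of Atserias and Hakoniemi [AH19] needs degree above the square root of the number of variables, which clique formulas do not reach. Deleting random vertices kills high-degree products of positive literals. It fails for negated literals, because one monomial can then confine each member of the clique to an arbitrary large set of vertices.

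### 1.1 Our Contribution

We show that SOS cannot improve on exhaustive search by more than a constant factor in the exponent.

**Theorem 1.1 (informal).** *For every $k$ between a universal constant and $n^{1-\varepsilon}$, there is an $n$-vertex graph with no $k$-clique whose $k$-clique formula requires SOS refutations of size $n^{\Omega(k)}$.*

The theorem places no limit on degree or coefficients, and it allows negated variables. It therefore applies also to Sherali-Adams, polynomial calculus over the reals, and resolution. The freedom in the coefficients is essential here, since Sherali-Adams with small coefficients does not even simulate resolution [GHJ+24].

One might hope that refutation becomes easy when the largest clique is far smaller than $k$. If the graph has no $s$-clique, exhaustive search takes size $n^{O(s)}$. This too is close to optimal.

**Theorem 1.2 (informal).** *Let $C\log^2k\le s\le k$ for a universal constant $C$, and let $n$ be large. There is an $n$-vertex graph with no $s$-clique whose $k$-clique formula requires SOS refutations of size $n^{\Omega(s/\log^2k)}$.*

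For instance, SOS has no refutations of size $f(k)\,n^{O(1)}$, for any function $f$, even on graphs with clique number below $\log^3k$. Both results are unconditional and are special cases of Theorem 5.5. They are worst-case results, and we prove nothing about Erdős–Rényi graphs.

### 1.2 Techniques

We start from a system of parity equations that is hard for SOS degree, and split each of its variables between a *pointer* and a *table*. Some vertices of our graph hold pointers and others hold tables. A monomial then factors into a function of the pointers times a function of the tables. The products of the table-side factors form a small positive semidefinite matrix $B(y)$ that depends on the tables $y$. We want to choose the pointers and average over $y$ so that $B$ becomes the square of a low-degree matrix polynomial in the original variables.

Lower bounds for semidefinite extended formulations [LRS15, KL26] achieve this up to a small additive error; see also [Ope26]. That is not enough for us, because a refutation can multiply the error by an arbitrarily large coefficient. This is the difficulty of the $\varepsilon$-sensitive lower bounds proposed by Hrubeš [Hru20], and Part [Par26] gives an example where exponentially large coefficients do make a hard instance easy. We remove the error in the first two of the following steps.

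**(i) Approximate multiplicatively.** We first trap the averaged matrix between two multiples of one low-degree square. The approximation is crude, but it is equally good in all directions, including those in which the matrix is extremely small. The proof combines a rescaling in the style of Forster [For02] with a dimension count.

**(ii) Absorb the error.** After dividing out this square, we are left with a matrix that is at least the identity. We average a second time, with weights that force the error to be both small and exactly of low degree. The identity plus such an error is itself a low-degree square.

**(iii) Compose along a tree.** Since no error remains, the construction can be nested. We place one copy of the parity system at every node of a binary tree. A true clique has to give up almost all of one subtree at each node, whereas SOS cannot rule out using everything.

### 1.3 Organization of This Paper

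Section 2 fixes definitions. Sections 3 and 4 carry out steps (i) and (ii). Section 5 constructs the graphs and proves the main theorem. Section 6 lists open problems.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and take logarithms to base 2. Expectations and densities refer to uniform distributions. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{\rm tr}$ are the operator, Frobenius and trace norms, and $A\preceq B$ means that $B-A$ is positive semidefinite (PSD).

Every Boolean variable $\mathsf x$ has a *twin* $\bar{\mathsf x}$, which takes the value $1-\mathsf x$. A clause $C$ is encoded as $h_C\ge0$, where $h_C$ is the sum of its literals minus 1.

**Definition 2.1 (SOS size).** An SOS refutation of a CNF formula is an identity (1.1) for the polynomials $h_C$, valid on all Boolean assignments, in which the $p_{j,l}$ are real polynomials in the variables and their twins. Its *size* is the number of distinct monomials occurring in the $p_{j,l}$.

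*Remark 2.2.* As in [AH19], and unlike in [LN15], monomials are counted inside the squares. Some such convention is needed, because every nonnegative function on the Boolean cube is a square. Allowing twins and ignoring repetitions only strengthens a lower bound.

**Definition 2.3 (Clique formula [LN15]).** Let $G$ have vertices $v_1,\dots,v_n$. The formula $k\text{-Clique}(G)$ has the following clauses, for all *positions* $i\ne i'$ in $[k]$:

- $\bar{\mathsf x}_{i,u}\vee\bar{\mathsf x}_{i',v}$ whenever $\{u,v\}$ is not an edge (the *edge clauses*);
- $\bar{\mathsf x}_{i,u}\vee\bar{\mathsf x}_{i,v}$ for $u\ne v$;
- $\mathsf z_{i,0}$, $\ \bar{\mathsf z}_{i,n}$, and $\bar{\mathsf z}_{i,j-1}\vee\mathsf x_{i,v_j}\vee\mathsf z_{i,j}$ for $j\in[n]$.

A scalar-, vector- or matrix-valued function on a product of $N$ finite sets has *degree at most $d$* if it is a sum of functions that each depend on at most $d$ coordinates. A *$d$-square* is a matrix-valued function $RR^{\mathsf T}$ where $R$ has degree at most $d$. Sums of $d$-squares are $d$-squares. For $\zeta\in\{\pm1\}^N$ we write $\zeta_J=\prod_{i\in J}\zeta_i$.

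The only proof complexity lower bound that we use is the following.

**Theorem 2.4 ([Gri01, Sch08]).** *There is $\alpha>0$ such that for all large $N$ there is a list of $8N$ equations $\zeta_i\zeta_j\zeta_l=\pm1$ over $\zeta\in\{\pm1\}^N$ with these properties.*

1. *No assignment satisfies more than $6N$ equations.*
2. *There is a linear functional $\tilde{\mathbb E}$ on functions of degree at most $\alpha N$ such that $\tilde{\mathbb E}1=1$, $\ \tilde{\mathbb E}p^2\ge0$ whenever $\deg p\le\alpha N/2$, and $\tilde{\mathbb E}[fp]=0$ whenever $f$ is the indicator that some fixed equation is violated and $\deg p\le\alpha N-3$.*

We also need two standard facts.

**Fact 2.5 (Auerbach's lemma).** *A finite-dimensional normed space has a basis of unit vectors in which every coordinate of every vector $u$ has absolute value at most $\|u\|$.*

**Fact 2.6.** *(a) The relative entropy of a random string with respect to the uniform distribution is at least the sum of the relative entropies of any family of disjoint substrings. (b) If $\mu$ has relative entropy at most $\Delta$ with respect to $\nu$, and $\mu(\mathcal E)\ge1/2$, then $\nu(\mathcal E)\ge2^{-2\Delta-2}$.*

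## 3 Multiplicative Approximation by Low-Degree Squares

Let $q$ be a power of two and let $\Sigma=\mathbb F_2^{\log q}$. Throughout this section $N,t,S$ are positive integers with

$$t\le N,\qquad S\le2^N,\qquad Q:=q^t\ge2^{10N}. \tag{3.1}$$

Let $D$ be the dimension of the space of real functions of degree at most $t$ on $\Sigma^N$, and let $M=SD$. Then

$$2^N\le Q^{0.1},\qquad D\le2^Nq^t\le Q^{1.1},\qquad M\le Q^{1.2}.$$

Put $r=q^6$ and $W=[r]^\Sigma$. Choose an integer $m'$ so large that $m=|W|m'$ satisfies $m'\ge2(2+\log m)$. These parameters depend only on $q$.

A *table* is an element $y\in Y=(\Sigma^m)^N$, and a *pointer* is an element $x\in[m]^N$. We write $y_x=(y_1(x_1),\dots,y_N(x_N))\in\Sigma^N$. The *fibre* of $(x,z)$ is the set $\{y:y_x=z\}$.

**Theorem 3.1.** *Let $B(y)$, $y\in Y$, be positive definite $S\times S$ matrices. There are a pointer $x$, positive weights $w(y)$, a set $\mathcal G\subseteq\Sigma^N$ of density at least $1-Q^{-2}$, and an $S\times M$ matrix-valued function $U$ of degree at most $t$, such that $Z(z)=\mathbb E[w(y)B(y)\mid y_x=z]$ satisfies*

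$$U(z)U(z)^{\mathsf T}\preceq Z(z)\preceq Q^{20}\,U(z)U(z)^{\mathsf T}\qquad\text{for all }z\in\mathcal G .$$

The factor $Q^{20}$ does not depend on the eigenvalues of the matrices $B(y)$.

### 3.1 Rescaling the Tables

Given weights $w$, define

$$Z_x(z)=\mathbb E[w(y)B(y)\mid y_x=z],\qquad \ell(x,y)=\operatorname{tr}\bigl(Z_x(y_x)^{-1}w(y)B(y)\bigr).$$

The number $\ell(x,y)$ measures the influence of $y$ within its fibre. The next lemma is a version of Forster's rescaling [For02] that treats all fibres at once.

**Lemma 3.2.** *There are positive weights such that $\mathbb E_x\,\ell(x,y)=S$ for every $y$.*

*Proof.* Write $w=e^\theta$, and minimize $\Psi(\theta)=\mathbb E_{x,z}\ln\det Z_x(z)$ subject to $\mathbb E\theta=0$. Since all $B(y)$ are positive definite,

$$\Psi(\theta)\ge S\cdot\mathbb E_{x,z}\max_{y_x=z}\theta(y)-c_B$$

for a constant $c_B$. The expectation on the right is continuous, positively homogeneous and nonnegative. It vanishes only if $\theta$ is constant on every fibre. In that case two pointers that differ in all coordinates show that $\theta$ is constant, and hence zero. So $\Psi$ tends to infinity with $\|\theta\|$, and it has a minimum.

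At the minimum, the derivative $\partial\Psi/\partial\theta(y)=\mathbb E_x\ell(x,y)/|Y|$ does not depend on $y$. The mean of $\ell(x,\cdot)$ on each fibre is $\operatorname{tr}I=S$, which proves the lemma. ∎

We fix these weights and from now on write $B$ for $wB$. Note that $\ell(x,y)\le Sm^N$ for all $x$ and $y$.

### 3.2 Low-Degree Functions Through a Given Vector

Let $\mathcal U$ be the $M$-dimensional space of functions $u:\Sigma^N\to\mathbb R^S$ of degree at most $t$. For each pointer $x$ define norms on $\mathbb R^S$ and on $\mathcal U$ by

$$|v|_{x,z}=\bigl(v^{\mathsf T}Z_x(z)^{-1}v\bigr)^{1/2},\qquad \|u\|_x=\mathbb E_z|u(z)|_{x,z}.$$

We will show that, for almost all tables $y$, every vector dominated by $B(y)$ is the value at $y_x$ of some $u\in\mathcal U$ of small norm. This needs some geometry.

A *line of direction* $c\in\Sigma$ in $W=[r]^\Sigma$ is a set of $r$ points that agree outside coordinate $c$. For distinct $p,p'\in W$, let $\operatorname{dir}(p,p')$ be the direction of the line through them if there is one, and $0$ otherwise. For $I\subseteq[N]$ and $c\in\Sigma^N$, an *$(I,c)$-flat* in $W^N$ is a product whose $i$th factor is a line of direction $c_i$ if $i\in I$, and a single point otherwise. The $(I,c)$-flats partition $W^N$ into sets of size $r^{|I|}$.

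Identify $[m]$ with $W\times[m']$. An array $P\in[m']^{[N]\times W}$ assigns to each $a\in W^N$ a pointer $x^a$, given by $x^a_i=(a_i,P_{i,a_i})$. Define

$$\bar\ell(P,b,y)=\mathbb E_{I,c,a}\,\ell(x^a,y),\qquad \lambda(x,y)=\mathbb E_{P,b}\bigl[\bar\ell(P,b,y)\mid x^b=x\bigr],$$

where $I$ and $c$ are uniform and $a$ is uniform in the $(I,c)$-flat through $b$. For uniform $P$ and $b$, both $x^b$ and $x^a$ are uniform pointers. Hence $\lambda>0$ and $\mathbb E_x\lambda(x,y)=S$.

**Definition 3.3.** A table $y$ is *good for $x$* if for every vector $v$ with $vv^{\mathsf T}\preceq B(y)$ there is $u\in\mathcal U$ with

$$u(y_x)=v\qquad\text{and}\qquad\|u\|_x\le Q^3\sqrt{\lambda(x,y)}.$$

Otherwise $y$ is *bad for $x$*. A pair $(x,z)$ is *spoiled* if at least a $1/(2Sm^N)$ fraction of its fibre is bad for $x$.

**Lemma 3.4.** *For every $z^*\in\Sigma^N$, the pair $(x,z^*)$ is spoiled for less than a $Q^{-3}$ fraction of the pointers $x$.*

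*Proof.* Suppose not. We will place bad tables at many points of $W^N$, and use linear dependencies among them to show that one of them is good.

*Step 1: placing bad tables.* Choose $P$ and $\sigma\in\Sigma^{[N]\times W}$ independently and uniformly. Say that $y$ *fits at* $b\in W^N$ if

1. $y$ is bad for $x^b$, and $y_{x^b}=z^*$;
2. $\bar\ell(P,b,y)\le2\lambda(x^b,y)$;
3. $y_i(p,P_{i,p})=\operatorname{dir}(p,b_i)+\sigma_{i,p}$ for all $i$ and all $p\in W\setminus\{b_i\}$.

Fix $b$ and condition on $x^b=x$, where $(x,z^*)$ is spoiled. Independently of $P$, draw $y$ uniformly from the bad tables in this fibre. Its relative entropy with respect to the uniform distribution on the fibre is at most $\log(2Sm^N)\le N(2+\log m)$.

Let $y_P$ be the string of entries on the left-hand side of condition 3. Shifting all the free entries of $P$ cyclically by a common amount gives $m'$ disjoint sets of table positions. By Fact 2.6(a) and the choice of $m'$, the pair $(P,y_P)$ therefore has relative entropy at most $N/2$ with respect to $P$ together with an independent uniform string.

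Let $\mathcal E$ be the set of all pairs $(P,y'_P)$ such that $y'$ satisfies conditions 1 and 2. By Markov's inequality, $(P,y_P)\in\mathcal E$ with probability at least $1/2$. The right-hand sides in condition 3 form a uniform string independent of $P$. By Fact 2.6(b), some table fits at $b$ with probability at least $2^{-N-2}$.

By averaging, we can fix $P$ and $\sigma$ so that the set $A$ of points at which some table fits satisfies

$$|A|\ge Q^{-3}2^{-N-2}|W|^N\ge Q^{-4}|W|^N.$$

For $b\in A$, choose a table $y^b$ that fits at $b$ and a vector $v^b$ witnessing that $y^b$ is bad for $x^b$. Put $\lambda_b=\lambda(x^b,y^b)$ and $\varphi(b)=v^b/\sqrt{\lambda_b}$.

*Step 2: linear dependencies.* Consider the vectors $\beta\in\mathbb R^A$ that satisfy

$$\sum_{b\in A\cap F}\beta(b)\varphi(b)=0 \tag{3.2}$$

for every $(J,c)$-flat $F$ with $|J|=t$. They also satisfy (3.2) when $|J|>t$, since such a flat is a disjoint union of smaller ones. There are $q|W|/r$ lines in $W$, so the number of scalar equations is at most

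$$S2^N(q/r)^t|W|^N\le Q^{-4.8}|W|^N\le|A|/2.$$

The orthogonal projection $\Pi$ onto the solution space therefore has trace at least $|A|/2$, and each of its rows satisfies (3.2).

Write $a\sim_{I,c}b$ if $a$ and $b$ lie in the same $(I,c)$-flat and differ in every coordinate of $I$. For $a\in A$ let

$$s_{I,c}(a)=\sum_{b\in A,\ b\sim_{I,c}a}\Pi_{ab}\,\varphi(b).$$

Define $u_a(z)=(-1)^{|I|}s_{I,c}(a)$, where $I=\{i:z_i\ne z_i^*\}$ and $c_i=z_i-\sigma_{i,a_i}$. By inclusion–exclusion,

$$u_a(z)=\sum_{J\subseteq[N]}(-1)^{|J|}\,\mathbf 1[z_i\ne z_i^*\text{ for all }i\in J]\sum_{b\in A\cap F_{J,c}(a)}\Pi_{ab}\,\varphi(b),$$

where $F_{J,c}(a)$ is the $(J,c)$-flat through $a$. The term for $J$ depends only on the coordinates of $z$ in $J$, and it vanishes if $|J|\ge t$. Thus

$$u_a\in\mathcal U,\qquad u_a(z^*)=\Pi_{aa}\,\varphi(a). \tag{3.3}$$

*Step 3: bounding the norms.* Fix $I$ and $c$. For $a\in A$, let $z(a)$ have entries $c_i+\sigma_{i,a_i}$ for $i\in I$ and $z_i^*$ for $i\notin I$. By conditions 1 and 3, if $b\in A$ and $a\sim_{I,c}b$, then $y^b$ lies in the fibre of $(x^a,z(a))$.

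Choose $f_a\in\mathbb R^S$ of norm 1 in the dual of $|\cdot|_{x^a,z(a)}$, with $\langle f_a,s_{I,c}(a)\rangle=|s_{I,c}(a)|_{x^a,z(a)}$. Define an $A\times A$ matrix by

$$H_{ab}=\langle f_a,\varphi(b)\rangle\,\mathbf 1[a\sim_{I,c}b].$$

Since $v^b(v^b)^{\mathsf T}\preceq B(y^b)$, we have $H_{ab}^2\le\ell(x^a,y^b)/\lambda_b$. Since $\|\Pi\|\le1$, we have

$$\sum_{a\in A}|s_{I,c}(a)|_{x^a,z(a)}=\sum_{a,b}\Pi_{ab}H_{ab}\le\|H\|_{\rm tr}.$$

To bound the trace norm, choose independent uniformly random subsets $W_i\subseteq W$ for $i\in I$. Let $H'$ keep the entries of $H$ with $a_i\in W_i$ and $b_i\notin W_i$ for all $i\in I$, and be zero elsewhere. Then $H=4^{|I|}\,\mathbb EH'$.

The matrix $H'$ is block diagonal, with one block for each flat. On the rows and columns that are kept, a block is a full matrix of inner products in $\mathbb R^S$. So $H'$ has rank at most $S|W|^N/r^{|I|}$. Using $\|H'\|_{\rm tr}\le\sqrt{\operatorname{rank}H'}\,\|H\|_F$, we get

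$$\|H\|_{\rm tr}\le4^N\Bigl(S|W|^N\sum_{b\in A}\mathbb E_{a\in F_{I,c}(b)}\,\ell(x^a,y^b)/\lambda_b\Bigr)^{1/2}.$$

For each $a$ the map $z\mapsto c$ in Step 2 is a bijection, so $\|u_a\|_{x^a}\le\mathbb E_c\sum_I|s_{I,c}(a)|_{x^a,z(a)}$. Summing over $a$, and using concavity of the square root and condition 2, gives

$$\sum_{a\in A}\|u_a\|_{x^a}\le8^N\bigl(2S|W|^N|A|\bigr)^{1/2}\le8^N\sqrt{2S}\,Q^2|A|\le\tfrac12Q^3|A|\le Q^3\sum_{a\in A}\Pi_{aa}.$$

Hence some $a$ has $\Pi_{aa}>0$ and $\|u_a\|_{x^a}\le Q^3\Pi_{aa}$. By (3.3), the function $\sqrt{\lambda_a}\,u_a/\Pi_{aa}$ lies in $\mathcal U$, takes the value $v^a$ at $z^*$, and has norm at most $Q^3\sqrt{\lambda_a}$. This contradicts the choice of $v^a$. ∎

*Proof of Theorem 3.1.* By Lemma 3.4 and Markov's inequality, there is a pointer $x$ such that $\mathbb E_y\lambda(x,y)\le3S$ and $(x,z)$ is spoiled for at most a $3Q^{-3}$ fraction of all $z$. Let $Z=Z_x$. Let $U_0$ have as its columns a basis $u_1,\dots,u_M$ of $(\mathcal U,\|\cdot\|_x)$ as in Fact 2.5. Let $\mathcal G$ consist of those $z$ for which $(x,z)$ is not spoiled and

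$$\mathbb E[\lambda(x,y)\mid y_x=z]\le3SQ^3,\qquad\sum_j|u_j(z)|_{x,z}\le MQ^3.$$

The complement of $\mathcal G$ has density at most $5Q^{-3}\le Q^{-2}$.

Fix $z\in\mathcal G$ and evaluate $U_0$ and $Z$ at $z$. The last inequality gives $U_0U_0^{\mathsf T}\preceq M^2Q^6Z\preceq Q^9Z$.

For the other direction, let $y$ be a good table in the fibre of $(x,z)$. Every $v$ with $vv^{\mathsf T}\preceq B(y)$ is a combination of the columns of $U_0$ with coefficients at most $Q^3\sqrt{\lambda(x,y)}$ in absolute value. So $vv^{\mathsf T}\preceq MQ^6\lambda(x,y)U_0U_0^{\mathsf T}$. Taking $v=B(y)f/(f^{\mathsf T}B(y)f)^{1/2}$ for arbitrary $f\neq0$ shows that $B(y)$ obeys the same bound.

The contribution $Z^{\rm bad}$ of the bad tables to $Z$ satisfies $\operatorname{tr}(Z^{-1}Z^{\rm bad})\le1/2$, because $\ell\le Sm^N$ and $(x,z)$ is not spoiled. Thus $Z^{\rm bad}\preceq Z/2$, and

$$Z\preceq2\cdot MQ^6\cdot3SQ^3\,U_0U_0^{\mathsf T}\preceq Q^{11}U_0U_0^{\mathsf T}.$$

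The theorem holds with $U=Q^{-9/2}U_0$. ∎

## 4 From Approximate Squares to Exact Squares

We now average a second time, from $\Sigma^N$ down to $\{\pm1\}^N$. Let $\chi_\eta(z)=(-1)^{\langle\eta,z\rangle}$ denote the characters of $\Sigma$ and of $\Sigma^N$. Given $\xi\in(\Sigma\setminus\{0\})^N$, we write $\mathbb E[\,\cdot\mid\zeta]$ for the average over all $z$ with $\chi_{\xi_i}(z_i)=\zeta_i$ for every $i$. This event has probability $2^{-N}$. Let $\xi_J$ agree with $\xi$ on $J$ and be zero elsewhere. Then

$$\mathbb E[f\mid\zeta]=\sum_{J\subseteq[N]}\zeta_J\,\mathbb E[f\chi_{\xi_J}]. \tag{4.1}$$

### 4.1 Two Averaging Lemmas

The first lemma gives a factorization with rapidly decaying Fourier coefficients. Factorizations of this kind drive the lower bounds in [LRS15, KL26] (see also [Ope26]), and the idea is not new here. We prove the version that we need.

**Lemma 4.1.** *Let $G$ be a PSD-valued function on $\Sigma^N$. For each $\xi$ there is a matrix-valued function $V(\zeta)=\sum_J\zeta_JV_J$ with $V(\zeta)V(\zeta)^{\mathsf T}=\mathbb E[G\mid\zeta]$, such that*

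$$\mathbb E_\xi\Bigl\|\sum_Jq^{|J|/2}V_J^{\mathsf T}V_J\Bigr\|_F^2\le\mathbb E_z\|G(z)\|_F^2.$$

*Proof.* First let $N=1$. Put $\bar G=\mathbb EG$ and $\Delta=\mathbb E[G\chi_\xi]$, and define symmetric matrices $V_0,V_1$ by $V_0\pm V_1=(\bar G\pm\Delta)^{1/2}$. Then $V_0^2+V_1^2=\bar G$ and $V_0V_1+V_1V_0=\Delta$. Since $V_0\succeq0$,

$$\|\Delta\|_F^2=2\operatorname{tr}(V_0^2V_1^2)+2\operatorname{tr}(V_0V_1V_0V_1)\ge2\operatorname{tr}(V_0^2V_1^2).$$

In an eigenbasis of $V_1$ with eigenvalues $\mu_j$ we have $(V_0)_{jj}\ge|\mu_j|$ and $\Delta_{jj}=2\mu_j(V_0)_{jj}$. Hence also $\|\Delta\|_F^2\ge4\operatorname{tr}V_1^4$. It follows that

$$\begin{aligned}\|V_0^2+\sqrt q\,V_1^2\|_F^2&=\|\bar G\|_F^2+2(\sqrt q-1)\operatorname{tr}(V_0^2V_1^2)+(q-1)\operatorname{tr}V_1^4\\&\le\|\bar G\|_F^2+(q-1)\|\Delta\|_F^2.\end{aligned}$$

By Parseval's identity, the average of the last expression over the $q-1$ choices of $\xi$ is $\mathbb E\|G\|_F^2$.

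For $N>1$, fix $\xi_N$ and apply this construction in the last coordinate, separately for each $z'\in\Sigma^{N-1}$. Let $T(z')$ be $V_0(z')$ stacked on top of $q^{1/4}V_1(z')$, and let $G'=TT^{\mathsf T}$. Since $\|G'\|_F=\|T^{\mathsf T}T\|_F$, we have $\mathbb E_{\xi_N,z'}\|G'\|_F^2\le\mathbb E\|G\|_F^2$.

Apply induction to $G'$, obtaining matrices $V'_J$ for $J\subseteq[N-1]$. Let $V_J$ be the top half of $V'_J$, and let $V_{J\cup\{N\}}$ be $q^{-1/4}$ times the bottom half. This leaves the weighted sum in the statement unchanged. Moreover $V=[\,I,\ \zeta_Nq^{-1/4}I\,]\,V'$, so $VV^{\mathsf T}=\mathbb E[G\mid\zeta]$. ∎

The second lemma removes high-degree coefficients exactly. It is a quantitative form of the dimension count behind the rank method of Razborov [Raz90], as applied by Pitassi and Robere [PR18].

**Lemma 4.2.** *Let $\mathcal T$ be a linear space of real functions on $\Sigma^N$, and let $d\le N$. For each $\xi$ there is a function $\omega:\Sigma^N\to\mathbb R$ such that $\mathbb E[\omega f\mid\zeta]$ has degree at most $d$ for all $f\in\mathcal T$, and*

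$$\mathbb E_\xi\,\mathbb E_z(\omega(z)-1)^2\le2^N(q-1)^{-d}\dim\mathcal T.$$

*Proof.* Let $\Pi$ be the orthogonal projection onto the span of all $f\chi_\eta$, where $f\in\mathcal T$ and $\eta$ has at most $N-d$ nonzero coordinates. Its rank is at most $2^N(q-1)^{N-d}\dim\mathcal T$. Put $\omega=\chi_\xi\cdot(\chi_\xi-\Pi\chi_\xi)$. For $|J|>d$,

$$\mathbb E[\omega f\chi_{\xi_J}]=\mathbb E\bigl[(\chi_\xi-\Pi\chi_\xi)\,f\chi_{\xi_{[N]\setminus J}}\bigr]=0,$$

so (4.1) gives the degree bound. Also $\mathbb E(\omega-1)^2=\mathbb E(\Pi\chi_\xi)^2$. The $(q-1)^N$ characters $\chi_\xi$ are orthonormal, so these quantities sum to at most the rank of $\Pi$. ∎

### 4.2 An Exact Factorization

**Definition 4.3 (Gadget).** Let $\mathcal X=[m]\times(\Sigma\setminus\{0\})\times\{\pm1\}$ and $\mathcal Y=\Sigma^m$. Define $g:\mathcal X\times\mathcal Y\to\{\pm1\}$ by $g((x,\xi,e),y)=e\cdot\chi_\xi(y(x))$. We apply $g$ coordinatewise to $\mathcal X^N\times\mathcal Y^N$.

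**Theorem 4.4.** *For every $0<\varepsilon<1$ there is a $q$ such that the following holds for all large $N$. Let $B(y)$, $y\in\mathcal Y^N$, be positive definite matrices of dimension $S\le2^N$. Then there are $\mathbf x\in\mathcal X^N$ and real weights $\mu(y)$ such that*

$$Z^*(\zeta)=\sum_{y:\ g(\mathbf x,y)=\zeta}\mu(y)B(y)$$

*is an $\varepsilon N$-square and is positive definite for every $\zeta$.*

*Proof.* Take $t=\lfloor\varepsilon N/401\rfloor$, $d=200t$ and $\log q=\lceil8020/\varepsilon\rceil$. Then (3.1) holds for large $N$. Let $x,w,\mathcal G,U,Z$ be given by Theorem 3.1.

For $z\in\mathcal G$ the matrix $U$ has full row rank. With $U^+=U^{\mathsf T}(UU^{\mathsf T})^{-1}$ and $\Gamma=U^+(Z-UU^{\mathsf T})(U^+)^{\mathsf T}$ we have

$$Z=U(I+\Gamma)U^{\mathsf T},\qquad0\preceq\Gamma\preceq(Q^{20}-1)I.$$

Set $\Gamma=0$ outside $\mathcal G$. Let $\psi(z)\in\mathbb R^D$ list the characters $\chi_\eta(z)$ for all $\eta$ with at most $t$ nonzero coordinates. Then $U(z)=\hat U\,(\psi(z)\otimes I)$ for a constant matrix $\hat U$. Put

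$$G=\psi\psi^{\mathsf T}\otimes\Gamma,\qquad H=\mathbf 1_{\mathcal G}\,\psi\psi^{\mathsf T}\otimes I+G.$$

Then $\mathbf 1_{\mathcal G}Z=\hat UH\hat U^{\mathsf T}$. Pointwise we have $\|H\|\le DQ^{20}\le Q^{21.1}$ and $\|G\|_F\le D\sqrt M\,Q^{20}\le Q^{21.7}$.

Apply Lemma 4.1 to $G$. Apply Lemma 4.2 to the span of the entries of $H$, which has dimension at most $(DM)^2\le Q^{4.6}$, and note that $(q-1)^{-d}\le Q^{-100}$. By Markov's inequality we can fix one $\xi$ for which both estimates hold up to a factor 3. For this $\xi$,

$$\|V_J\|\le q^{-|J|/4}Q^{11}\ \text{ for all }J,\qquad\mathbb E|\omega-1|\le Q^{-47}. \tag{4.2}$$

In each coordinate $i$, pick a representative of each coset of $\{0,\xi_i\}$ in $\Sigma$, with $0$ representing its own coset. Let $\psi'$ be the part of $\psi$ indexed by those $\eta$ that consist of representatives. Given $\zeta$, every entry of $\psi$ equals an entry of $\psi'$ times some $\zeta_J$ with $|J|\le t$. So there is a matrix-valued function $C(\zeta)$ of degree at most $t$ such that

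$$U=C(\zeta)(\psi'\otimes I),\qquad\mathbf 1_{\mathcal G}Z=C(\zeta)H'C(\zeta)^{\mathsf T},$$

where $H'$ is the principal submatrix of $H$ corresponding to $\psi'$. By (4.1), $\mathbb E[\psi'\psi'^{\mathsf T}\mid\zeta]=I$.

Let $V'$ consist of the corresponding rows of $\sum_{|J|\le d}\zeta_JV_J$, and define the symmetric matrix $E(\zeta)$ by

$$\mathbb E[\omega H'\mid\zeta]=I+V'(\zeta)V'(\zeta)^{\mathsf T}+E(\zeta). \tag{4.3}$$

By the choice of $\omega$, the function $E$ has degree at most $2d$. It is the sum of three errors, whose operator norms we bound using (4.2) and the density of $\mathcal G$.

- Replacing $\omega$ by 1 costs at most $2^NQ^{-47}Q^{21.1}\le Q^{-25}$.
- Replacing $\mathbf 1_{\mathcal G}$ by 1 in $H'$ costs at most $2^NQ^{-2}D\le Q^{-0.8}$.
- Truncating $V$ at degree $d$ costs at most $2\cdot4^Nq^{-d/4}Q^{22}\le Q^{-27}$.

Hence $\|E(\zeta)\|\le2^{-N-1}$ for all $\zeta$, and the Fourier coefficients of $E$ satisfy $\sum_J\|E_J\|\le1/2$. The identity

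$$\|E_J\|I+\zeta_JE_J=\Bigl(\frac{1+\zeta_J}2\Bigr)^2(\|E_J\|I+E_J)+\Bigl(\frac{1-\zeta_J}2\Bigr)^2(\|E_J\|I-E_J)$$

now shows that $I/2+E$ is a $2d$-square. So (4.3) is a $2d$-square that is positive definite everywhere. Therefore

$$\mathbb E[\omega\mathbf 1_{\mathcal G}Z\mid\zeta]=C(\zeta)\,\mathbb E[\omega H'\mid\zeta]\,C(\zeta)^{\mathsf T}$$

is a $(t+2d)$-square, and $t+2d\le\varepsilon N$. Every $\zeta$ arises from some $z\in\mathcal G$, because $Q^{-2}<2^{-N}$. So $C(\zeta)$ has full row rank, and the square is positive definite.

Finally, let $\mathbf x$ have coordinates $(x_i,\xi_i,1)$, and let $\mu(y)=2^N|Y|^{-1}w(y)\,\omega(y_x)\,\mathbf 1_{\mathcal G}(y_x)$. Then $Z^*$ is the square above. ∎

From now on we fix $\varepsilon=\alpha/3$, so that $\mathcal X$ and $\mathcal Y$ have constant size. We also fix a parity system as in Theorem 2.4, with $N$ large. Linear functionals are applied to matrices entrywise.

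**Corollary 4.5.** *Let $B(y)$, $y\in\mathcal Y^N$, be PSD matrices of dimension at most $2^{N-2}$. There are $\mathbf x\in\mathcal X^N$ and a linear functional $L$ on functions of $y$ such that $L(1)=1$, $\ L(B)\succeq0$, and $L(f(g(\mathbf x,\cdot)))=0$ for the violation indicator $f$ of every equation.*

*Proof.* Fix $\Lambda>\max_y\|B(y)\|$. For $\delta>0$, apply Theorem 4.4 to the block diagonal matrices $(1)\oplus(B+\delta I)\oplus(\Lambda I-B)$. The first diagonal entry $v(\zeta)$ of $Z^*$ is positive and has degree at most $2\alpha N/3$.

Multiplying the signs in $\mathbf x$ by $e\in\{\pm1\}^N$ replaces $Z^*(\zeta)$ by $Z^*(e\zeta)$, which is again an $\varepsilon N$-square. The average of $\tilde{\mathbb E}[v(e\zeta)]$ over $e$ is the mean of $v$. We may therefore assume that $\tilde{\mathbb E}v>0$. Extend $\tilde{\mathbb E}$ linearly to all functions of $\zeta$ in any way, and put

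$$L_\delta(F)=\frac1{\tilde{\mathbb E}v}\ \tilde{\mathbb E}\Bigl[\sum_{y:\ g(\mathbf x,y)=\zeta}\mu(y)F(y)\Bigr].$$

Then $L_\delta(1)=1$ and $L_\delta(f(g(\mathbf x,\cdot)))=\tilde{\mathbb E}[fv]/\tilde{\mathbb E}v=0$. Since $\tilde{\mathbb E}Z^*\succeq0$, we also have $-\delta I\preceq L_\delta(B)\preceq\Lambda I$.

Take a sequence $\delta\to0$ along which $\mathbf x$ is constant and $L_\delta(B)$ converges. The tuples of values that linear functionals take on a fixed finite list of functions form a linear subspace, which is closed. So the limiting values are attained by some functional $L$. ∎

## 5 Size Lower Bounds for Clique Formulas

### 5.1 The Hard Graphs

As in the reduction of Feige et al. [FGL+96], vertices will be partial assignments and edges will express consistency. Let $E_1,\dots,E_k$ be sets of equations of the parity system, and let $I_i\subseteq[N]$ be the set of variables occurring in $E_i$. Distribute the positions $1,\dots,k$ as evenly as possible among the leaves of a complete binary tree of depth $h$. At each internal node above it, a position is either on the *left* or on the *right*.

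**Definition 5.1 (Tree graph).** The graph $G$ has parts $V_1,\dots,V_k$. A vertex in $V_i$ is a choice of one *label* for each internal node $\nu$ above position $i$. The label belongs to $\mathcal X^{I_i}$ if $i$ is on the left at $\nu$, and to $\mathcal Y^{I_i}$ if it is on the right.

For $i\ne j$, two vertices in $V_i$ and $V_j$ *clash* at an internal node $\nu$ above both positions if one of the following holds.

- They are on the same side, and their labels at $\nu$ disagree on $I_i\cap I_j$.
- They are on opposite sides, and applying $g$ to their labels at $\nu$ violates an equation in $E_i\cap E_j$.

Two vertices are adjacent if they lie in different parts and do not clash at any node.

**Lemma 5.2.** *Suppose that any $\tau$ of the sets $E_i$ together contain more than $7N$ equations. Then every clique in $G$ has at most $h(\tau-1)+\lceil k/2^h\rceil$ vertices.*

*Proof.* Suppose that a clique has at least $\tau$ vertices on each side of a node $\nu$. Their labels at $\nu$ are consistent on each side, so they extend to some $\mathbf x\in\mathcal X^N$ and $y\in\mathcal Y^N$. The assignment $g(\mathbf x,y)$ satisfies every equation that is covered by both sides. There are more than $6N$ such equations, contradicting Theorem 2.4.

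So we can walk from the root to a leaf, leaving at most $\tau-1$ clique vertices behind at each step. The leaf holds at most $\lceil k/2^h\rceil$ positions. ∎

### 5.2 Ruling Out Small Refutations

Let $\Omega=V_1\times\dots\times V_k$. A *product function* on $\Omega$ has the form $f_1(v_1)\cdots f_k(v_k)$ with arbitrary real-valued $f_i$. Let $\operatorname{clash}:\Omega\to\mathbb N$ count the clashes in a tuple, over all pairs and all nodes.

**Lemma 5.3.** *Let $\mathcal T$ be spanned by at most $2^{N-2}$ product functions. There is a linear functional $L$ on $\mathbb R^\Omega$ with $L(1)=1$, $\ L(\operatorname{clash})=0$, and $L(p^2)\ge0$ for all $p\in\mathcal T$.*

*Proof.* We prove the same statement for every subtree by induction, keeping only the positions, labels and clashes that belong to the subtree. For a leaf there are no labels, the domain is a single point, and $L$ is evaluation at that point.

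At an internal node, consider $\mathbf x\in\mathcal X^N$ and $y\in\mathcal Y^N$. Give the left positions the restrictions of $\mathbf x$ as their labels at this node, and give the right positions the restrictions of $y$. The $j$th product function then becomes $a_j^{\mathbf x}b_j^y$. Here $a_j^{\mathbf x}$ is a product function for the left subtree that does not depend on $y$, and $b_j^y$ is a product function for the right subtree that does not depend on $\mathbf x$.

By induction, for every $y$ there is a functional $L_y$ for the right subtree such that $B(y)=\bigl(L_y(b_j^yb_l^y)\bigr)_{j,l}$ is PSD. Apply Corollary 4.5 to $B$, obtaining $\mathbf x$ and a functional $L_0$. By induction again, there is a functional $L_{\mathbf x}$ for the left subtree such that $A=\bigl(L_{\mathbf x}(a_j^{\mathbf x}a_l^{\mathbf x})\bigr)_{j,l}$ is PSD. Define

$$L(F)=L_0\bigl(y\mapsto(L_{\mathbf x}\otimes L_y)(F|_{\mathbf x,y})\bigr).$$

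Clearly $L(1)=1$. The matrix of values of $L$ on pairwise products of the given functions is the entrywise product of $A$ and $L_0(B)$, which is PSD by the Schur product theorem.

The clashes inside the two subtrees contribute zero by induction. At the current node only opposite sides can clash, and the number of these clashes is a linear combination of the functions $f(g(\mathbf x,y))$. The functional $L_0$ vanishes on these. ∎

**Lemma 5.4.** *Suppose that $G$, possibly with isolated vertices added, has $n\ge2$ vertices. Then every SOS refutation of $k\text{-Clique}(G)$ has size at least $2^{N/2}/(12n^2)$.*

*Proof.* Each tuple in $\Omega$ defines a truth assignment. Set $\mathsf x_{i,v}=1$ if $v$ is the $i$th vertex of the tuple, and set $\mathsf z_{i,j}=1$ if that vertex comes after $v_j$ in the enumeration. Set all other variables to 0. Each variable depends on one entry of the tuple, so every monomial becomes a product function.

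On $\Omega$ we can write each axiom as $h_C=r_C^2-e_C$ for product functions $r_C$ and $e_C$. For an edge clause, take $r_C=\bar{\mathsf x}_{i,u}\bar{\mathsf x}_{i',v}$ and $e_C=\mathsf x_{i,u}\mathsf x_{i',v}$. Any other clause is satisfied throughout $\Omega$ and involves a single position, so we take $r_C=\sqrt{h_C}$ and $e_C=0$. We treat the first sum in (1.1) as belonging to the axiom $1\ge0$. There are at most $4n^4$ axioms in total.

Consider a refutation of size $K$. Let $\mathcal T$ be spanned by all functions $r_C\,\mathsf m$ and $e_C\,\mathsf m\mathsf m'$, where $\mathsf m$ and $\mathsf m'$ range over the monomials of the refutation and the constant 1. These are at most $32n^4K^2$ product functions. Suppose that this number is at most $2^{N-2}$, and take $L$ from Lemma 5.3.

We have $L(e_C)=L(e_C^2)\ge0$. The function $\operatorname{clash}$ is a combination of the nonzero $e_C$ in which all coefficients are positive. Hence $L(e_C^2)=0$ for all $C$.

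Let $p$ be one of the squared polynomials. Both $e_C$ and $e_Cp^2$ lie in $\mathcal T$, so the Cauchy–Schwarz inequality gives $L(e_Cp^2)=L(e_C\cdot e_Cp^2)=0$. Therefore $L(h_Cp^2)=L((r_Cp)^2)\ge0$. Applying $L$ to (1.1) yields $-1\ge0$. So $32n^4K^2>2^{N-2}$, and the lemma follows. ∎

### 5.3 The Main Theorem and Its Consequences

It remains to choose the sets $E_i$. We choose them at random, as in the randomized graph products of Berman and Schnitger [BS92].

**Theorem 5.5.** *There are universal constants $c,C>0$ with the following property. Let $s\le k\le n$ be positive integers, put $\rho=\log(2k/s)$, and assume that $s\ge C\rho^2$ and $\log(n/k)\ge C\rho^2$. Then there is a graph $G$ on $n$ vertices such that:*

1. *$G$ has no clique of size $s$.*
2. *Every SOS refutation of $k\text{-Clique}(G)$ has size at least $(n/k)^{cs/\rho^2}$.*

*Proof.* Let $\gamma=\log\max(|\mathcal X|,|\mathcal Y|)$, which is a constant. Set

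$$h=\lceil\rho\rceil+1,\qquad\tau=\Bigl\lfloor\frac s{2h}\Bigr\rfloor,\qquad b=\Bigl\lfloor\frac{\log(n/k)}{162\gamma h}\Bigr\rfloor,\qquad N=\tau b.$$

We have $2\le h\le3\rho$ and $2^h\ge4k/s$. If $C$ is large, then $\tau\ge s/(4h)$, $\ b\ge3h$, and

$$N\ge c_1\,s\log(n/k)/\rho^2\ge c_1C\max\{s,\log(n/k)\}$$

for a constant $c_1>0$ that does not depend on $C$. Also $\log n\le\log(n/k)+\log s+\rho\le3\max\{s,\log(n/k)\}$. So a large enough $C$ ensures that $N$ is as large as the preceding results require, and that $12n^2\le2^{N/4}$.

Form each $E_i$ by drawing $54b$ equations independently and uniformly. Since $ek/\tau\le eh2^h\le2^{3h}$, we have $\binom k\tau\le2^{3h\tau}\le2^N$. The probability that some $\tau$ of the sets all miss some $N$ equations is thus at most

$$2^N\cdot2^{8N}\cdot(7/8)^{54N}<1.$$

Fix sets for which this does not happen, and let $G$ be the tree graph. By Lemma 5.2, its cliques have size at most $(s/2-h)+(s/4+1)<s$.

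Each $I_i$ has at most $162b$ elements, so $|V_i|\le2^{162\gamma bh}\le n/k$. Add isolated vertices to reach $n$ vertices. By Lemma 5.4, every refutation has size at least $2^{N/4}\ge(n/k)^{c_1s/(4\rho^2)}$. ∎

Taking $s=k$ gives $\rho=1$ and the bound $(n/k)^{\Omega(k)}$, which is Theorem 1.1. Using $\rho\le\log k$ gives Theorem 1.2. In the other direction, exhaustive search over the first $s$ positions gives resolution and SOS refutations of size $n^{O(s)}$ [LN15].

**Corollary 5.6.** *The lower bound in Theorem 5.5 also holds for monomial size in Sherali-Adams and in polynomial calculus over $\mathbb R$, both with twin variables, and for resolution.*

*Proof.* A monomial equals its own square on Boolean assignments, so a Sherali-Adams refutation is an SOS refutation.

For polynomial calculus we follow the idea of Berkholz [Ber18]. Here a clause is encoded by the monomial indicating that it is false, and on $\Omega$ this monomial equals $e_C$. Suppose that a refutation has at most $2^{N/4}$ monomials. Apply Lemma 5.3 to these monomials together with the functions $e_C$. As before, $L(p^2)=0$ for every axiom $p$. By Cauchy–Schwarz, this property is preserved by linear combinations. It is also preserved when a line $\mathsf xp$ is derived from $p$, since $L((\mathsf xp)^2)=L(p\cdot\mathsf xp)=0$. The last line is 1, which contradicts $L(1)=1$.

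For resolution, associate with each clause the monomial indicating that it is false, and apply Lemma 5.3 in the same way. If $\mathsf m$ is the monomial of a clause inferred from clauses with monomials $\mathsf m_1,\mathsf m_2$, then $\mathsf m^2=\mathsf m\mathsf m_1+\mathsf m\mathsf m_2$. For a weakening step, $\mathsf m^2=\mathsf m\mathsf m_1$. So $L(\mathsf m^2)=0$ again propagates to the empty clause. ∎

*Remark 5.7 (Explicit graphs).* For $s=k$ no randomness is needed. Corollary 4.5 and Lemmas 5.3 and 5.4 use only property 2 of Theorem 2.4, which also holds for unsatisfiable Tseitin systems on explicit cubic expanders [Gri01]. Take $h=1$, and on each side let the sets $E_i$ partition the equations evenly. A $k$-clique would then yield a satisfying assignment. With $N=\Theta(k\log(n/k))$, the graph can be built in time polynomial in $n$.

## 6 Concluding Remarks

We have shown that the worst-case SOS size of the $k$-clique formula is $n^{\Theta(k)}$, and that most of this hardness remains when the clique number is far below $k$. The proof uses only that monomials are product functions. It therefore also applies when a refutation may introduce new variables for arbitrary real functions of a single clique member.

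The main remaining problem is to prove the same bound for Erdős–Rényi graphs. Our argument depends on arranging tables in prescribed patterns, and we do not know how to find such structure in a random graph. It would also be interesting to remove the factor $\rho^2$ from Theorem 5.5, which would show that exhaustive search is optimal for every gap. Finally, our constant $c$ is very small, and the true constant in the exponent is unknown.
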